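# Small linear and semidefinite relaxations of knapsack polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every 0/1 knapsack polytope on $n$ items, of covering or packing type, has an LP relaxation with integrality gap $1+\varepsilon$ for all nonnegative objectives and size $n^{O(1)}(1/\varepsilon)^{O(\log n/\log\log n)}$. For min-knapsack, no polynomial-size LP with any constant gap was known. For max-knapsack, this gives the first scheme of size $f(\varepsilon)\,n^{O(1)}$. With semidefinite constraints we obtain size $(n/\varepsilon)^{O(1)}$ for both problems. The main tool is a randomized comparison of integers whose error bound has a certificate of small nonnegative or semidefinite rank.

## 1. Introduction

Algorithms for weighted covering problems, including the primal-dual framework of Peis, Verschae and Wierz [PVW], are usually analysed against an exponentially large LP with truncated coefficients. For a single covering constraint, this is the knapsack-cover relaxation of Carr, Fleischer, Leung and Phillips [CFLP], which has integrality gap 2. Even for one constraint, it has been open whether a polynomial-size LP can achieve a bounded gap.

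For $w\in\mathbb R^n_{\ge0}$ and $T\in\mathbb R$, the *covering* and *packing knapsack polytopes* are
$$\operatorname{conv}\{x\in\{0,1\}^n: w\cdot x\ge T\}\quad\text{and}\quad\operatorname{conv}\{x\in\{0,1\}^n: w\cdot x\le T\}.$$
Let $P\neq\emptyset$ be one of them. A *$(1+\varepsilon)$-relaxation* of $P$ is a convex set $Q$ with $P\subseteq Q\subseteq[0,1]^n$ such that, for **every** $c\ge0$,
$$\min_P c\cdot x\le(1+\varepsilon)\min_Q c\cdot x\ \ \text{(covering)},\qquad \max_Q c\cdot x\le(1+\varepsilon)\max_P c\cdot x\ \ \text{(packing)}.$$
The set $Q$ has *LP size* at most $s$ if $Q=\{x:\exists a\in\mathcal K,\ (x,a)\in L\}$ for an affine space $L$ and $\mathcal K=\mathbb R^s_{\ge0}$. *SDP size* is defined in the same way, with $\mathcal K$ the cone of $s\times s$ positive semidefinite matrices.

### Previous results

Van Vyve and Wolsey [VW] asked whether knapsack polytopes have $(1+\varepsilon)$-relaxations of polynomial size. Exact LP formulations can require size $2^{\Omega(\sqrt n)}$ [PV], and auxiliary variables are necessary even for approximation schemes [FS].

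* **Covering.** The best known bound is due to Bazzi, Fiorini, Huang and Svensson [BFHS]: gap $2+\varepsilon$ with LP size $(1/\varepsilon)^{O(1)}n^{O(\log n)}$. They leave open whether polynomial size is possible for any constant gap. The formulations of Bienstock and McClosky [BM] depend on the objective, so they do not answer this question.
* **Packing.** Bienstock [Bi] obtained gap $1+\varepsilon$ with LP size $n^{O(1/\varepsilon)}$. The Lasserre hierarchy gives SDP size $n^{O(1/\varepsilon)}$ [KMN]. Whether LP size $f(\varepsilon)\,n^{O(1)}$ is possible is called a "notorious open problem" in [BFHS].

### New results

Throughout, $n\ge4$, $0<\varepsilon<1$, logarithms are binary, and all implied constants are absolute.

**Theorem 1.** Every covering or packing knapsack polytope has a $(1+\varepsilon)$-relaxation of LP size
$$n^{O(1)}\,(1/\varepsilon)^{O(\log n/\log\log n)}.$$

**Theorem 2.** Every covering or packing knapsack polytope has a $(1+\varepsilon)$-relaxation of SDP size $(n/\varepsilon)^{O(1)}$.

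The size in Theorem 1 is polynomial even for $\varepsilon=1/\mathrm{polylog}(n)$. It is always at most $2^{O(1/\varepsilon)}n^{O(1)}$, because $\log(1/\varepsilon)\log n/\log\log n=O(1/\varepsilon)$ when $1/\varepsilon>\log n$. Theorem 1 therefore settles both open problems above. Theorem 2 gives the fully polynomial scheme asked for in [VW] when semidefinite constraints are allowed. Section 7 gives consequences for general covering programs.

We do not obtain LP size $(n/\varepsilon)^{O(1)}$: for $\varepsilon=1/\mathrm{poly}(n)$ our bound is $n^{O(\log n/\log\log n)}$. As in the main theorem of [BFHS], we bound the size of the formulations and make no claim about the time needed to write them down.

### Idea of the proof

Give Alice a feasible point $x$ and Bob a cost vector $c$ with optimum 1. We need a small nonnegative factorization of the matrix $c\cdot x-(1-\varepsilon)$. This matrix telescopes along the knapsack dynamic program, whose values are determined by comparing an integer of Alice with integers of Bob. Such comparisons have cheap randomized protocols [Ni].

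Small error is not enough, however. A matrix can be entrywise close to one of small nonnegative rank while its own nonnegative rank is large [CLRS, §3.4]. We need the matrix "$\delta$ minus the error probability" to have a small factorization too. Sections 3 and 4 construct comparisons with this property. Section 5 arranges the dynamic program so that error $\delta=\Theta(\varepsilon^3)$, independent of $n$, suffices. Section 6 reduces packing to covering.

The view of factorizations as protocols comes from [FFGT]. The use of Karchmer–Wigderson games in this setting comes from [Hr, BFHS]. Those papers use the monotone game, whereas we need only the non-monotone one.

## 2. Preliminaries

A *kernel* is a function $M:X\times Y\to\mathbb R$. We say that Alice holds the first argument and Bob the second. Products of kernels are pointwise. A *rectangle* is a set $X'\times Y'\subseteq X\times Y$.

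Let $\operatorname{rk}_+M$ be the least $s$ such that $M(x,y)=\langle a(x),b(y)\rangle$ with $a(x),b(y)\in\mathbb R^s_{\ge0}$. Define $\operatorname{rk}_{\rm psd}M$ likewise, with $s\times s$ positive semidefinite matrices. We write $\operatorname{rk}$ for either notion. The following facts are standard and follow directly from the definitions.

* We have $\operatorname{rk}_{\rm psd}\le\operatorname{rk}_+$, $\operatorname{rk}(M+N)\le\operatorname{rk}M+\operatorname{rk}N$, and $\operatorname{rk}(MN)\le\operatorname{rk}M\cdot\operatorname{rk}N$.
* Substituting a function of $x$ for $x$, or a function of $y$ for $y$, does not increase $\operatorname{rk}$.
* Forming nonnegative combinations of the columns $M(\cdot,y)$ does not increase $\operatorname{rk}$. In particular, Bob may integrate over a parameter of his input. All our integrands are step functions.
* A nonnegative kernel that depends on $x$ only through a function with $s$ values has $\operatorname{rk}_+\le s$.
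* We have $\operatorname{rk}_{\rm psd}(M^2)\le\operatorname{rank}M$, since $\langle a,b\rangle^2=\langle aa^{\mathsf T},bb^{\mathsf T}\rangle$.

**Notation.** Given a *budget* $S\ge2$, write
$$M\preceq N\quad\text{if}\quad\operatorname{rk}(N-M)\le S^{O(1)}.$$
The exponent is an absolute constant, uniform over any indexed family of relations. We may add or chain $S^{O(1)}$ such relations, and multiply a relation by a kernel that is $\succeq0$. We may also verify a relation separately on each part of a partition into $S^{O(1)}$ rectangles. Our proofs nest these operations only a bounded number of times.

We use the easy direction of the factorization theorem [Ya, GPT].

**Fact A.** Let $X\subseteq\{0,1\}^n$, and let $(\ell_y)_{y\in Y}$ be affine functions. Suppose the kernel $\ell_y(x)$ on $X\times Y$ has $\operatorname{rk}\le s$. Then all $\ell_y$ are nonnegative on some set $Q$ of size at most $s+2n$ with $\operatorname{conv}X\subseteq Q\subseteq[0,1]^n$.

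Indeed, take $Q=\{x\in[0,1]^n:\exists a\in\mathcal K\ \forall y,\ \ell_y(x)=\langle a,b(y)\rangle\}$.

**Fact B.** Let $f$ be an affine function on $\{0,1\}^N$ and let $\tau\in\mathbb R$. The set $\{u:f(u)\le\tau\}\times\{v:f(v)>\tau\}$ can be partitioned into $N^{O(1)}$ rectangles, on each of which $u_i\ne v_i$ for a fixed $i$.

A threshold function has integer weights with $O(N\log N)$ bits [Mu]. By carry-save addition, it has a fan-in-two Boolean circuit of depth $O(\log N)$, with negations allowed. The Karchmer–Wigderson protocol [KW] for this circuit finds a differing coordinate with $O(\log N)$ bits of communication. Its leaves give the partition.

## 3. Selecting the first difference

Alice holds $u\in\{0,1\}^d$ and Bob holds $v\in\{0,1\}^d$. Put $z=u\oplus v$, and regard functions of $z$ as kernels in $(u,v)$.

**Definition.** A *$(d,\delta)$-selector of size $S$* is a family of functions $F_1,\dots,F_{d+1}$ of $z$ such that:

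1. $\sum_jF_j=1$, and $F_j=z_jF_j$ for $j\le d$.
2. Every $F_j$, and every kernel $z_i(\delta-F_{>i})$ with $i\le d$, has $\operatorname{rk}\le S$.

Here $F_{>i}=\sum_{j=i+1}^{d+1}F_j$, and $F_{\le i}$ and $F_{<i}$ are defined similarly.

Think of $F_j$ as the probability of answering "the first difference is at $j$", where $d+1$ means "no difference". The second condition certifies that a given difference is overlooked with probability at most $\delta$. By padding with zeros, a selector also serves for all shorter lengths.

### 3.1 Nonnegative rank

**Proposition 3.** For $d\ge4$ and $0<\delta\le1/2$, there is a $(d,\delta)$-selector for $\operatorname{rk}_+$ of size $d^{O(1)}(1/\delta)^{O(\log d/\log\log d)}$.

*Proof.* Let $k=\lceil\sqrt{\log d}\rceil$ and $m=\lceil\log d/\log k\rceil$. Choose a power of two $q$ with $2mk^2/\delta\le q<4mk^2/\delta$, and put $\eta=k^2/q\le\delta/(2m)$. We use the budget $q^{m+k}$, which is of the claimed order.

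**Hashes.** Pad $z$ to length $k^m$, and place its entries from left to right on the leaves of a complete $k$-ary tree of height $m$. Identify a vector $g$ over $\mathbb F_q$ with the polynomial $g(\rho)=\sum_a g_a\rho^{a-1}$.

Fix a seed $r\in\mathbb F_q^m$. At leaf $j$, put $h_j=z_j$. At a node $\nu$ of height $t\geq 1$ with children $\nu1,\dots,\nu k$, put
$$g_\nu=(h_{\nu1},\dots,h_{\nu k}),\qquad h_\nu=g_\nu(r_t).$$
Every $h_\nu$ is an $\mathbb F_2$-linear function of $z$. A nonnegative function of $s$ linear maps from $z$ to $\mathbb F_q$ has $\operatorname{rk}_+\le q^s$, because it depends on $u$ only through the values of those maps at $u$. In particular, every nonnegative function of one vector $g_\nu$ is $\succeq0$.

**A random descent.** Let $e(g)=\Pr_{\rho\in\mathbb F_q}[g(\rho)=0]$. This equals 1 for a zero or empty vector, and is at most $k/q$ for any other vector of length at most $k$. For $g\in\mathbb F_q^k$, define
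$$\pi_a(g)=\frac{\mathbf 1[g_a\ne0]\;e(g_1,\dots,g_{a-1})}{1+\eta}.$$
Then $\sum_a\pi_a(g)\le1$. If $a$ is the first nonzero position of $g$, then $\pi_a(g)\ge1-\eta$. Also $\operatorname{rk}_+\pi_a(g_\nu)\le q^3$, since this kernel is an average over $\rho$ of nonnegative functions of two linear maps.

Set $p_{\rm root}=1$ and $p_{\nu a}=p_\nu\pi_a(g_\nu)$, so that $\operatorname{rk}_+p_\nu\le q^{3m}$. For $j\le d$, let $F_j=\mathbb E_r\,p_j$. Then $F_j\succeq0$, and $F_j$ vanishes when $z_j=0$. Moreover,
$$F_{d+1}:=1-\sum_{j\le d}F_j=\mathbb E_r\sum_{\nu\text{ internal}}p_\nu\Big(1-\sum_a\pi_a(g_\nu)\Big)\succeq0 .$$

**A difference survives hashing.** Fix a leaf $i$, and let $\nu_0=i,\nu_1,\dots,\nu_m$ be its path to the root. Put $B_t=\prod_{s=0}^t\mathbf 1[h_{\nu_s}\neq0]$, so $B_0=z_i$. Neither $B_{t-1}$ nor $g_{\nu_t}$ depends on $r_t$, and $B_{t-1}=1$ implies $g_{\nu_t}\ne0$. Therefore
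$$\mathbb E_{r_t}B_t-(1-\eta)B_{t-1}=B_{t-1}\big(\eta-e(g_{\nu_t})\big)^+\succeq0.$$
Averaging and chaining these relations gives
$$\mathbb E_rB_m\succeq(1-\eta)^m z_i. \tag{1}$$

**The descent does not pass a surviving difference.** Call a node *early* if its leftmost leaf is at most $i$. Let $Z_t$ be the sum of $p_\nu$ over the early nodes of height $t$. Thus $Z_m=1$ and $\mathbb E_rZ_0=F_{\le i}$.

Suppose $\nu$ is early and internal, and $B_mp_\nu\ne0$. We claim that $g_\nu\ne0$ and that its first nonzero entry belongs to an early child.

* If $\nu$ is an ancestor of $i$, its child toward $i$ has nonzero hash. That child and its left siblings are early.
* Otherwise, all children of $\nu$ are early and $\nu$ is not the root. Then $p_\nu\neq0$ forces $h_\nu\ne0$, and hence $g_\nu\ne0$.

The claim gives
$$B_m\big(Z_{t-1}-(1-\eta)Z_t\big)=\sum_{\substack{\nu\text{ early}\\ \text{of height }t}}B_m\,p_\nu\Big(\sum_{a:\,\nu a\text{ early}}\pi_a(g_\nu)-(1-\eta)\Big)^{+}\succeq0 .$$
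Also $z_i-B_m\succeq 0$, since it is a nonnegative function of $m+1$ hashes. Hence $z_iZ_0\succeq B_mZ_0\succeq(1-\eta)^mB_m$. Averaging over $r$ and using (1),
$$z_iF_{\le i}\succeq(1-\eta)^{2m}z_i\succeq(1-\delta)z_i.$$
This says that $z_i(\delta-F_{>i})\succeq0$. ∎

### 3.2 Semidefinite rank

**Proposition 4.** For $d\ge4$ and $0<\delta\le1/2$, there is a $(d,\delta)$-selector for $\operatorname{rk}_{\rm psd}$ of size $(d/\delta)^{O(1)}$.

*Proof.* We use the budget $d/\delta$. We amplify a constant-error equality test by an expander walk [AKS], and write the usual analysis as a sum of squares.

**A constant-error test.** Take the hashes of Proposition 3 with error parameter $1/2$. Then $q^{m+k}=d^{O(1)}$ and $(1-\eta)^m\ge3/4$. Let $\Omega$ be the set of pairs $\omega=(r,\varphi)$, where $\varphi:\mathbb F_q\to\mathbb F_2$ is linear. Put
$$a(\omega)=\mathbf 1[\varphi(h_{\rm root})=0],\qquad \bar a=\mathbb E_\omega a(\omega)=1-\tfrac12\Pr_r[h_{\rm root}\ne0].$$
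We have $|\Omega|=d^{O(1)}$ and $\operatorname{rk}_+a(\omega)\le2$. Since $z_i\mathbf 1[h_{\rm root}\ne0]\succeq B_m$, relation (1) gives
$$z_i\bar a\preceq\tfrac58z_i\qquad\text{for all }i. \tag{2}$$

**Amplification.** For $f\in\mathbb R^\Omega$, write $\|f\|^2=\mathbb E_\omega f(\omega)^2$. Constant-degree expanders exist on every number of vertices (see [Al]). So there is a symmetric stochastic matrix $A$ on $\Omega$, with $O(1)$ nonzero entries per row, such that
$$\|Af\|^2\le(\mathbb Ef)^2+\tfrac18\|f\|^2\qquad\text{for all }f. \tag{3}$$

Define vectors of kernels by $f_0=a$ and $f_{t+1}(\omega)=a(\omega)\,(Af_t)(\omega)$. Put $N_t=\|f_t\|^2$. Each $f_t(\omega)$ has $\operatorname{rk}_+\le2^{O(t+1)}$. For $t=O(\log(d/\delta))$, we claim that
$$N_{t+1}\preceq\|Af_t\|^2\preceq(\mathbb Ef_t)^2+\tfrac18N_t\preceq\big(\bar a+\tfrac18\big)N_t.$$
The first difference equals $\mathbb E_\omega(1-a(\omega))(Af_t)(\omega)^2$. By (3), the second is a positive semidefinite quadratic form in $f_t$. It is therefore a sum of at most $|\Omega|$ squares of kernels, each of ordinary rank $(d/\delta)^{O(1)}$. Since $a^2=a$ and $af_t=f_t$, the third difference equals
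$$\tfrac12\,\mathbb E_{\omega,\omega'}\big(a(\omega)f_t(\omega')-a(\omega')f_t(\omega)\big)^2.$$
This proves the claim.

Multiplying by $z_i$ and using (2) gives $z_iN_{t+1}\preceq\frac34z_iN_t$. Also $N_0=\bar a\preceq1$. So for a suitable $t=O(\log(d/\delta))$, the function $E=N_t$ of $z$ satisfies
$$E(0)=1,\qquad E\succeq0,\qquad z_iE\preceq(\delta/d)\,z_i\quad\text{for all }i. \tag{4}$$

**From equality to selection.** Put $E_j=E(z_1,\dots,z_{j-1},0,\dots,0)$ for $1\le j\le d+1$. Then $E_1=1$, and $E_j=E_{j+1}$ whenever $z_j=0$. Telescoping gives
$$\sum_{j\le i}z_jE_j=1-E_{i+1}+\sum_{j\le i}z_jE_{j+1}.$$
Define $F_j=z_jE_j/(1+\delta)$ for $j\le d$, and $F_{d+1}=1-F_{\le d}$. By this identity and (4),
$$(1+\delta)F_{d+1}=E_{d+1}+\sum_{j\le d}\big(\delta/d-z_jE_{j+1}\big)\succeq0,$$
$$(1+\delta)\,z_iF_{\le i}=z_i\Big(1+\sum_{j<i}z_jE_{j+1}\Big)\succeq z_i.$$
The last relation implies $z_iF_{\le i}\succeq(1-\delta)z_i$, as required. ∎

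## 4. Comparing integers

In Sections 4 and 5, $\operatorname{rk}$ is either notion of rank. We fix a $(d,\delta)$-selector with $d\ge n$, and a budget $S\ge d$ that is at least its size.

The definition of a selector bounds the probability of overlooking a *fixed* position. We first extend this to positions found after seeing the answer, without losing a factor of $d$.

**Lemma 5.** Let $W_{ij}$, for $1\le i<j\le d+1$, be kernels with $W_{ij}\succeq0$ and $W_{ij}=z_iW_{ij}$. Suppose $\sum_{i<j}W_{ij}\preceq F_j$ for every $j$. Then $\sum_{i,j}W_{ij}\preceq2\delta$.

*Proof.* By the selector properties,
$$W_{ij}=W_{ij}F_{>i}+W_{ij}F_{\le i}\preceq\delta W_{ij}+W_{ij}F_{<j}.$$
Summing, and then using $F_l=z_lF_l$, gives
$$\sum_{i,j}W_{ij}\preceq\delta+\sum_jF_jF_{<j}=\delta+\sum_{l\le d}F_lF_{>l}\preceq\delta+\delta\sum_{l\le d}F_l\preceq2\delta.\qquad∎$$

Now consider three successive selector calls. In each call, each player forms a string from that player's input and the earlier answers. The *weight* $F_J$ of an outcome $J=(j_1,j_2,j_3)$ is the product of the three selector values.

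We say that $J$ is *refuted* on a rectangle $R$ if $R$ can be partitioned into $S^{O(1)}$ rectangles as follows. Each piece has a label $(t,i)$ with $i<j_t$, and the two strings of call $t$ differ at position $i$ throughout that piece.

**Lemma 6.** If each outcome $J$ is refuted on a possibly empty rectangle $R_J$, then $\sum_JF_J\mathbf 1_{R_J}\preceq6\delta$.

*Proof.* Fix $t$ and the answers before call $t$, and let $F$ be the selector of that call. For an outcome $J$ extending those answers, let $F'_J$ be the product of the selector values of calls $t,\dots,3$. Let $W_{ij}$ be the sum of $F'_J\mathbf 1_{R'}$ over all such $J$ with $j_t=j$, and over all pieces $R'$ of $R_J$ labelled $(t,i)$.

We have $F_j=\sum_{J:j_t=j}F'_J$. So $F_j-\sum_iW_{ij}$ is a sum of the same kind, taken over the other pieces and the complements of the $R_J$. Each complement is a disjoint union of two rectangles, so this difference is $\succeq0$.

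Lemma 5 now gives $\sum W_{ij}\preceq2\delta$. Multiply by the weight of the earlier answers and sum over them; these weights add up to 1. Finally, sum over $t$. ∎

Represent an integer $a\in[-2^{d-1},2^{d-1})$ by the bits $a_1,\dots,a_d$ of $a+2^{d-1}$, most significant first. All integers compared below lie in this range. Our substitute for $\mathbf 1[a>b]$ is
$$G(a,b)=\sum_{j\le d}\mathbf 1[a_j=1,\,b_j=0]\;F_j(a\oplus b).$$
Its complement is $1-G=F_{d+1}+\sum_{j\le d}\mathbf 1[a_j=0,b_j=1]F_j$. Hence $0\preceq G\preceq1$.

**Lemma 7.** Fix real numbers $\tau,w_1,\dots,w_n$. Alice holds $x\in\{0,1\}^n$ and integers $a,a^1,\dots,a^{n+1}$. Bob holds $y\in\{0,1\}^n$ and integers $b,b^1,\dots,b^{n+1}$. Suppose that for all $l$,
$$a-a^l\le\tau+\sum_{i<l}w_ix_i,\qquad b-b^l\ge\tau+\sum_{i<l}w_iy_i.$$
Then
$$G(a,b)\preceq\sum_{l=1}^{n+1}F_l(x\oplus y)\,G(a^l,b^l)+6\delta.$$

*Proof.* Write $G=G(a,b)$ and $G^l=G(a^l,b^l)$. Since $G^l(1-G)\succeq0$, we have $G-G^l\preceq G(1-G^l)$. It therefore suffices to show
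$$\sum_lF_l(x\oplus y)\,G\,(1-G^l)\preceq6\delta.$$

Call the selector on $(x,y)$, with answer $l$. Then call it on $(a,b)$, with answer $j$, and on $(a^l,b^l)$, with answer $j'$. The sum above equals $\sum_JF_J\mathbf 1_{R_J}$, where $J=(l,j,j')$ and $R_J$ is the rectangle defined by:

* $j\le d$, $a_j=1$ and $b_j=0$;
* either $j'=d+1$, or $a^l_{j'}=0$ and $b^l_{j'}=1$.

For $j\le d$, let $[a]_j$ be the integer with bits $a_1,\dots,a_{j-1},1,0,\dots,0$. Let $[a]_{d+1}=a$. In both cases, $[a]_j$ is an affine function of the bits of $a$ before position $j$. On $R_J$ we have
$$a\ge[a]_j,\qquad b<[b]_j,\qquad a^l\le[a^l]_{j'},\qquad b^l\ge[b^l]_{j'}.$$
Consequently,
$$[a]_j-[a^l]_{j'}-\sum_{i<l}w_ix_i\ \le\ \tau\ <\ [b]_j-[b^l]_{j'}-\sum_{i<l}w_iy_i.$$
The two outer expressions are the same affine function, evaluated on Alice's bits and on Bob's bits. It involves only positions before the three answers. By Fact B, $J$ is refuted on $R_J$, and Lemma 6 applies. ∎

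**Corollary 8.** Let $\tau$ be a constant. On any rectangle where the stated hypothesis holds:

* (a) If $a-a'\le\tau\le b-b'$, then $G(a,b)\preceq G(a',b')+6\delta$.
* (b) If $a\le\tau\le b$, then $G(a,b)\preceq6\delta$.
* (c) If $\tau$ is an integer and $a\ge\tau>b$, then $G(a,b)\succeq1-7\delta$.

*Proof.* For (a), use Lemma 7 with $x=y=0$, $a^l=a'$ and $b^l=b'$. For (b), use (a) and $G(0,0)=0$. For (c), we have $1-a\le1-\tau\le0-b$, so (a) gives $G(1,0)\preceq G(a,b)+6\delta$. The representations of 1 and 0 differ only in the last bit, so $G(1,0)\ge1-\delta$. ∎

## 5. Covering knapsack

Let $X=\{x\in\{0,1\}^n:w\cdot x\ge T\}$. We may assume $0\notin X$, since otherwise $P$ is the cube.

We may also assume that $T$ and the $w_i$ are positive integers with $O(n\log n)$ bits. To see this, consider the system
$$w'\ge\mathbf 1,\qquad w'\cdot x\ge T'\ \ (x\in X),\qquad w'\cdot x\le T'-1\ \ (x\in\{0,1\}^n\setminus X).$$
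It is feasible, by perturbing and scaling $(w,T)$. Its coefficients lie in $\{0,\pm1\}$, so Cramer's rule and clearing denominators give an integer solution of that length.

Sort the items so that $w_1\ge\dots\ge w_n$. Choose $d=O(n\log n)$ with $d\ge n$ and $2^{d-1}>1+\sum_iw_i$. Put
$$\gamma=\varepsilon/8,\qquad K=\lceil4/\gamma^2\rceil,\qquad\delta=\gamma/(26K).$$
Alice holds $x\in X$. Bob holds $c\ge0$ with $\min_{x'\in X}c\cdot x'=1$.

**Proposition 9.** $(1+\gamma)\,c\cdot x\succeq1-3\gamma$.

This implies both theorems for covering. Fact A gives a set $Q$ of size $S^{O(1)}$ with gap at most $(1+\gamma)/(1-3\gamma)\le1+\varepsilon$. Objectives with optimum zero are handled by $Q\subseteq[0,1]^n$. Since $\delta=\Theta(\varepsilon^3)$, Propositions 3 and 4 give the stated sizes.

To prove Proposition 9, let Bob mark his cheap items by setting $y_i=\mathbf 1[c_i\le\gamma]$. We construct two potentials:

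* A fine potential $\Lambda$ follows the exact dynamic program. It incurs an error only at positions where $x$ and $y$ differ.
* A coarse potential $\Psi$ uses rounded weights and incurs no error.

We can switch from $\Lambda$ to $\Psi$ at any cheap item that Alice omits, because buying that item repairs all later rounding.

### 5.1 The fine potential

For $0\le k\le n$, Alice knows $U_k=\sum_{i>k}w_ix_i$. For $\theta\in\mathbb R$, Bob knows
$$t_k(\theta)=\begin{cases}\max\{w(B):B\subseteq\{k+1,\dots,n\},\ c(B)<\theta\},&\theta>0,\\[2pt] -1-\sum_{i\le k}w_i,&\theta\le0.\end{cases}$$
For $\beta\in\{0,1\}$ and all $\theta$,
$$t_{k-1}(\theta)\ge t_k(\theta-c_k\beta)+w_k\beta. \tag{5}$$
If $\theta-c_k\beta>0$, take an optimal set for the right side and add item $k$ when $\beta=1$. Otherwise, the right side is at most $-1-\sum_{i<k}w_i$, which is the least value of $t_{k-1}$.

Treat $\theta$ as part of Bob's input, and put $G_k(\theta)=G(U_k,t_k(\theta))$. Let $x^{(k)}$ and $y^{(k)}$ be $x$ and $y$ with their first $k$ entries set to zero. Define
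$$H_k(\theta)=\sum_{l=k+1}^{n+1}F_l\big(x^{(k)}\oplus y^{(k)}\big)\;G_{l-1}\Big(\theta-\sum_{k<i<l}c_iy_i\Big),\qquad\Lambda_k=\int_0^1H_k(\theta)\,d\theta.$$
Thus $H_k$ skips to the next difference between $x$ and $y$ before making its comparison. The selector values with $l\le k$ vanish, so $0\preceq H_k\preceq1$ and $0\preceq\Lambda_k\preceq1$.

**Lemma 10.** We have $\Lambda_0\succeq1-13\delta$, $\Lambda_n=0$, and
$$\Lambda_{k-1}-\Lambda_k\preceq c_kx_k+13\delta\,\mathbf 1[x_k\ne y_k].$$

*Proof.* Apply Lemma 7 to $x^{(k)},y^{(k)}$ with $\tau=0$, $a=U_k$ and $b=t_k(\theta)$. For $l>k$, let $(a^l,b^l)$ be the pair compared in the $l$-th term of $H_k$. For $l\le k$, let it be $(a,b)$. Alice's hypothesis holds with equality, and Bob's follows by iterating (5). We obtain
$$G_k(\theta)\preceq H_k(\theta)+6\delta. \tag{6}$$

For $0<\theta\le1$, we have $U_0\ge T>t_0(\theta)$, because sets of cost below 1 are infeasible. Corollary 8(c) and (6) give $\Lambda_0\succeq1-13\delta$. For $\theta>0$, we have $H_n(\theta)=G(0,0)=0$, so $\Lambda_n=0$.

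Now work on one of the four rectangles on which $x_k$ and $y_k$ are constant. If $x_k=y_k$, then $x^{(k-1)}\oplus y^{(k-1)}=x^{(k)}\oplus y^{(k)}$. This gives the exact identity
$$H_{k-1}(\theta)=H_k(\theta-c_kx_k).$$
If $x_k\ne y_k$, the terms with $l>k$ in $H_{k-1}$ have total selector weight $\preceq\delta$. Hence
$$H_{k-1}(\theta)\preceq G_{k-1}(\theta)+\delta. \tag{7}$$
By (5), Corollary 8(a) applies with $\tau=w_kx_k$. Together with (6) and (7), it gives
$$H_{k-1}(\theta)\preceq G_k(\theta-c_kx_k)+7\delta\preceq H_k(\theta-c_kx_k)+13\delta.$$

In both cases, $\alpha=c_kx_k$ is a function of Bob's input on the rectangle, and
$$\int_0^1H_k(\theta-\alpha)\,d\theta=\Lambda_k+\int_{-\alpha}^0H_k(\theta)\,d\theta-\int_{1-\alpha}^1H_k(\theta)\,d\theta\preceq\Lambda_k+\alpha.$$
Integrating the relations for $H_{k-1}$ completes the proof. ∎

### 5.2 The coarse potential

Put $\rho_k=w_k/n$ for $k\ge1$, and $\rho_0=\rho_1$. Since the weights are sorted,
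$$s_k(x):=\lfloor U_k/\rho_k\rfloor\in\{0,\dots,n^2\}.$$
Form a layered graph as follows. For each $x'\in\{0,1\}^n$ and each $k\ge1$, include an arc from $(k-1,s_{k-1}(x'))$ to $(k,s_k(x'))$ with label $x'_k$ and length $c_kx'_k$.

Let $\Psi_k$ be the minimum of 1 and the distance from $(k,s_k(x))$ to $(n,0)$. Then
$$0\preceq\Psi_k\preceq1,\qquad\Psi_n=0,\qquad\Psi_{k-1}-\Psi_k\preceq c_kx_k. \tag{8}$$
Indeed, these inequalities hold pointwise, and they depend on $x$ only through $(s_{k-1}(x),s_k(x),x_k)$.

**Lemma 11.** On the rectangle where $x_k=0$ and $y_k=1$, we have $\Lambda_{k-1}-2\gamma\preceq\Psi_k$.

*Proof.* Subdivide the rectangle so that $s_k=s_k(x)$ is constant. Then $\Psi_k$ is a function of Bob's input.

Suppose $\Psi_k+\gamma<\theta\le1$. Then $\Psi_k<1$, so there is a path of length $\Psi_k$ from $(k,s_k)$ to $(n,0)$. Denote its nodes by $(i,s_i)$ and its labels by $\beta_i$. Each arc comes from an actual vector $x'$, so
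$$s_{i-1}\rho_{i-1}\le w_i\beta_i+(s_i+1)\rho_i.$$
Summing over $i>k$ gives $s_k\rho_k\le\sum_{i>k}w_i\beta_i+(n-1)\rho_k$.

Since $w_k=n\rho_k$, the set $\{k\}\cup\{i>k:\beta_i=1\}$ has weight at least $(s_k+1)\rho_k$. Its cost is at most $\gamma+\Psi_k<\theta$. Therefore
$$U_{k-1}=U_k<(s_k+1)\rho_k\le t_{k-1}(\theta).$$
Corollary 8(b) and (7) give $H_{k-1}(\theta)\preceq7\delta$ for these $\theta$. For all $\theta\in[0,1]$, we thus have
$$H_{k-1}(\theta)\preceq\mathbf 1[\theta\le\Psi_k+\gamma]+7\delta.$$
Integrate, and use $7\delta\le\gamma$. ∎

### 5.3 Proof of Proposition 9

We switch between the potentials gradually, under the control of a counter. Put
$$C_k=\Big(K+\sum_{i\le k}(x_i-y_i)\Big)^+,\qquad\sigma_k=\min\{1,C_k/K\},\qquad\Lambda'_k=\Lambda_k-2\gamma,$$
and define
$$\Pi_k=\sigma_k\Lambda'_k+(1-\sigma_k)\Psi_k-13\delta\,C_k.$$
We claim that
$$\Pi_{k-1}-\Pi_k\preceq(1+\gamma)c_kx_k. \tag{9}$$
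Partition the inputs into $O(n^2)$ rectangles on which $x_k$, $y_k$, $\sum_{i<k}x_i$ and $\sum_{i<k}y_i$ are constant. On each of them, $C_{k-1},C_k,\sigma_{k-1},\sigma_k$ are constants.

**Case 1: $x_k=y_k$.** The counter does not change, so (9) follows from Lemma 10 and (8).

**Case 2: $x_k=0$ and $y_k=1$.** Here $C_k\le C_{k-1}$ and $\sigma_k\le\sigma_{k-1}$. Write
$$\begin{aligned}\Pi_{k-1}-\Pi_k={}&\sigma_k(\Lambda'_{k-1}-\Lambda'_k)+(1-\sigma_{k-1})(\Psi_{k-1}-\Psi_k)\\&+(\sigma_{k-1}-\sigma_k)(\Lambda'_{k-1}-\Psi_k)-13\delta(C_{k-1}-C_k).\end{aligned}$$
By Lemma 10, (8) and Lemma 11, this is $\preceq13\delta\big(\sigma_k-(C_{k-1}-C_k)\big)$. That constant is nonpositive, because $\sigma_k>0$ implies $C_{k-1}-C_k=1$.

**Case 3: $x_k=1$ and $y_k=0$.** Here $c_k>\gamma$, $0\le C_k-C_{k-1}\le1$ and $0\le\sigma_k-\sigma_{k-1}\le1/K$. Write
$$\begin{aligned}\Pi_{k-1}-\Pi_k={}&\sigma_k(\Lambda'_{k-1}-\Lambda'_k)+(1-\sigma_k)(\Psi_{k-1}-\Psi_k)\\&+(\sigma_k-\sigma_{k-1})(\Psi_{k-1}-\Lambda'_{k-1})+13\delta(C_k-C_{k-1}).\end{aligned}$$
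Using Lemma 10, (8) and $\Psi_{k-1}-\Lambda'_{k-1}\preceq2$, we get
$$\Pi_{k-1}-\Pi_k\preceq c_k+26\delta+2/K\preceq c_k+\gamma^2\preceq(1+\gamma)c_k.$$

This proves (9). At the two ends,
$$\Pi_0=\Lambda_0-2\gamma-13\delta K\succeq1-3\gamma,\qquad\Pi_n=-2\gamma\sigma_n-13\delta C_n\preceq0.$$
Summing (9) over $k$ gives $(1+\gamma)\,c\cdot x\succeq\Pi_0-\Pi_n\succeq1-3\gamma$. ∎

## 6. Packing knapsack

Bienstock [Bi] enumerates the $O(1/\varepsilon)$ heaviest items of a solution. We replace this enumeration by a covering relaxation.

Fix $x_i=0$ for items with $w_i>T$, and discard those items. By a perturbation that preserves the feasible set, assume $w_1\ge\dots\ge w_n>0$. Put
$$K=\lceil4/\varepsilon\rceil,\qquad\varepsilon'=\frac{\varepsilon}{2K(K+1)}.$$
For $\ell\le n$ and $0\le j\le K$, let
$$X(\ell,j,T')=\Big\{x\in\{0,1\}^\ell:\ \sum_ix_i=j,\ \sum_iw_ix_i\le T'\Big\}.$$

**Lemma 12.** Each nonempty $X'=X(\ell,j,T')$ is contained in a convex set $Q'\subseteq[0,1]^\ell$ such that
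$$\max_{Q'}p\cdot x\le\max_{X'}p\cdot x+\varepsilon/2\qquad\text{for all }p\in[0,1]^\ell.$$
The set $Q'$ obeys the size bound for covering with accuracy $\varepsilon'$.

*Proof.* Take $M>T'+\sum_iw_i$, and consider the covering constraint
$$\sum_{i\le\ell}(M-w_i)x_i\ge jM-T'.$$
Its 0/1 solutions are the points of $X'$ and all points with more than $j$ ones. Let $Q'$ be the intersection of its $(1+\varepsilon')$-relaxation with the hyperplane $\sum_ix_i=j$.

Given $p$, use the costs $c_i=K+1-p_i$. A point with more than $j$ ones costs at least $(j+1)K\ge j(K+1)$. So the covering optimum is $V=j(K+1)-\max_{X'}p\cdot x$. Every $x\in Q'$ therefore satisfies
$$j(K+1)-p\cdot x\ge(1-\varepsilon')V\ge V-\varepsilon/2.\qquad∎$$

Denote this set by $Q(\ell,j,T')$. Let $Q$ be the convex hull of the following $O(n^2)$ pieces, omitting those whose set $X(\cdot)$ is empty:

1. $Q(n,j,T)$, for $0\le j<K$ with $j\le n$.
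2. $Q(\ell,K,T-sw_\ell)\times L_{\ell,s}$, for $1\le\ell\le n$ and $0\le s\le n$, where
$$L_{\ell,s}=\Big\{(x_i)_{i>\ell}\in[0,1]^{n-\ell}:\sum_{i>\ell}w_ix_i\le(s+1)w_\ell\Big\}.$$

**Size.** Use Balas's union construction [Ba]. Homogenize the formulation of each piece $\nu$ with a multiplier $\lambda_\nu\geq 0$, and impose $0\le x^\nu\le\lambda_\nu\mathbf 1$, $\sum_\nu\lambda_\nu=1$ and $x=\sum_\nu x^\nu$. This is valid for both LPs and SDPs, and adds $O(n)$ to the size of each piece. Since $\varepsilon'=\Theta(\varepsilon^3)$, the total size is as claimed.

**Containment.** A feasible 0/1 point with fewer than $K$ items lies in a piece of the first kind. For any other feasible point, let $\ell$ be the index of its $K$-th item, and let $s=\lfloor\sum_{i>\ell}w_ix_i/w_\ell\rfloor$. The point lies in the corresponding piece of the second kind.

**Gap.** Scale a nonzero profit vector $p\ge0$ so that the integer optimum is 1. Each single item is feasible, so $p\in[0,1]^n$. By Lemma 12, pieces of the first kind have profit at most $1+\varepsilon/2$.

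For a piece of the second kind, let $B$ be a most profitable set in $X(\ell,K,T-sw_\ell)$. Let $B'$ be the support of an optimal vertex of $L_{\ell,s}$. That vertex has at most one fractional coordinate, so $w(B')\le(s+2)w_\ell$. Hence $w(B\cup B')\le T+2w_\ell$.

Every item of $B$ weighs at least $w_\ell$. Removing the two least profitable items of $B$ therefore makes $B\cup B'$ feasible. The profit lost is at most $2p(B)/K\le2/K$, since $B$ itself is feasible. The profit on this piece is thus at most
$$p(B)+p(B')+\varepsilon/2\le1+2/K+\varepsilon/2\le1+\varepsilon.$$
This completes the proofs of Theorems 1 and 2. ∎

## 7. Covering programs, and the remaining question

**Corollary 13.** Consider a feasible system $Ax\ge r$, $x\in\{0,1\}^n$, where $A\ge0$ has $m$ rows. Let $P_i$ be the covering knapsack polytope of row $i$. The system has a relaxation $Q$, independent of the objective, such that
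$$x\in Q\quad\Longrightarrow\quad\min\{\mathbf 1,(1+\varepsilon)x\}\in P_1\cap\dots\cap P_m,$$
where the minimum is coordinatewise. One can take $Q$ of LP size $m\,n^{O(1)}(1/\varepsilon)^{O(\log n/\log\log n)}$, or of SDP size $m\,(n/\varepsilon)^{O(1)}$.

*Proof.* Intersect the $(1+\varepsilon)$-relaxations of the $P_i$. For $x\in Q$, the separation theorem gives $(1+\varepsilon)x\in P_i+\mathbb R^n_{\ge0}$. So $\min\{\mathbf 1,(1+\varepsilon)x\}$ dominates a point of $P_i$. It belongs to $P_i$ because $P_i$ is upward closed within the cube. ∎

Points of $\bigcap_iP_i$ satisfy all knapsack-cover inequalities. Hence every integrality-gap bound for the knapsack-cover LP of a 0/1 covering program holds, up to a factor $1+o(1)$, for an LP of polynomial size. For example, flow cover on a line has a polynomial-size LP with gap $4+o(1)$, by the factor-4 analysis of [BBFNS] in its primal-dual form [PVW].

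It remains open whether LP size $(n/\varepsilon)^{O(1)}$ is possible. Our proof uses semidefiniteness only to construct the equality test (4). A function $E$ satisfying (4) with nonnegative ranks $(d/\delta)^{O(1)}$ would therefore give fully polynomial LP relaxations for both knapsack problems.
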